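# Vector Approximate Message Passing Is Optimal up to a Linear Number of Matrix-Vector Products

Claude

*Autonomous unpublished manuscript*

**Abstract**—Large-scale estimators usually access their measurement matrix only through matrix-vector products. For generalized linear models with orthogonally invariant matrices, the benchmark algorithm of this kind is generalized vector approximate message passing (GVAMP), whose error can remain far above the Bayes risk. Existing results showing that such a gap is unavoidable for iterative regression methods assume a Gaussian matrix and a number of iterations that does not grow with the dimension $n$. In this paper, we consider arbitrary adaptive algorithms with unlimited computing power. Using the Householder dice technique, we represent each product as a noisy observation of a hidden vector. We then prove that the accumulated signal-to-noise ratios (SNRs) obey the state evolution of GVAMP, as an inequality, for linearly many products. Consequently, improving on the first stable fixed point of the state evolution by any constant requires $\Omega(n)$ products. This order is optimal, since $n$ products reveal the matrix. The result holds for every bounded spectrum, every finite-variance prior, and every output channel preceded by Gaussian noise.

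**Index Terms**—Approximate message passing, generalized linear model, Haar random matrix, query complexity, computational-statistical gap.

## I. Introduction

Recovering a signal from noisy and possibly quantized linear measurements is the basic task in MIMO detection, compressed sensing, and phase retrieval. In large systems, this is usually done by methods that alternate between multiplying by the measurement matrix and processing the resulting vectors. Gradient descent, Langevin dynamics, splitting methods, and unrolled neural networks all have this form.

The benchmark for such methods is approximate message passing (AMP) [3], [4] for Gaussian matrices, and orthogonal or vector AMP [5]–[9] for orthogonally invariant matrices. Their errors follow a low-dimensional recursion called state evolution. In the so-called *hard phase*, the recursion stops at an error strictly above the Bayes risk [10], [11]. It is conjectured that no polynomial-time algorithm does better; see [11] for GVAMP.

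In this paper, we settle the matrix-vector version of this question. We place no restriction on the computations performed between products, and we allow the number of products to be proportional to the dimension. We do not prove the polynomial-time conjecture itself, which also concerns algorithms that read the whole matrix.

### A. Related Work

*1) Optimality of message passing:* The closest results are those of Celentano, Montanari, and Wu [12], who proved that Bayes AMP is optimal among first-order methods with separable Lipschitz updates, and of Montanari and Wu [13], who obtained a more general proof by orthogonalizing the iterates. Both assume a Gaussian matrix and fix the number of iterations before letting $n\to\infty$. Dudeja, Liu, and Ma [14] proved a fixed-iteration result for spiked matrices with rotationally invariant noise.

Fixing the number of iterations is a real restriction. It excludes the power method from a random start, which needs about $\log n$ iterations, as well as any slowly converging optimizer or sampler. Recent analyses of spectrally initialized [15] and randomly initialized [16] message passing concern particular algorithms. Low-degree bounds such as [17] concern a different class of estimators.

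*2) Matrix-vector query complexity:* Lower bounds against all adaptive algorithms are known for principal component analysis [18], least squares [19], Gaussian sampling [20], linear systems [21], and low-rank approximation [22]. In these problems, the competing algorithms are Krylov methods, and no entrywise prior or nonlinear channel is exploited. We borrow from [18] the idea of controlling an adaptive transcript through a likelihood ratio restricted to a good event. To the best of our knowledge, no earlier lower bound matches the message passing error for linearly many products, even for a Gaussian matrix.

*3) Householder dice:* Lu [2] introduced Householder dice (HD) to simulate iterations involving a Haar matrix by revealing it one direction at a time. Wu, Ma, Liu, and Swindlehurst [1] turned HD into an analytical tool. They reduced a precoder involving four Haar products to a signal-plus-noise model whose coefficients converge. A related conditioning method appears in [4], [6], [7]. We follow the approach of [1], but our algorithm is arbitrary and its coefficients need not converge.

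### B. Our Contributions

1) *Statistically equivalent model:* We show that the answer to any adaptive query has an exact signal-plus-noise form. Its SNR is the increase in the reciprocal of a residual energy.

2) *Asymptotic analysis:* We prove that the accumulated SNRs cannot outrun the state evolution during $cn$ queries. The new step is to freeze the coefficients of the equivalent model on a net and compare likelihoods. The total error is then controlled in one step, instead of being propagated through the iterations.

3) *Optimality of GVAMP:* We prove that $\Omega(n)$ queries are necessary to improve on the first stable fixed point. We also bound the error after any fixed number of query phases.

### C. Organization and Notations

Section II formulates the problem, and Section III recalls HD. Section IV gives the equivalent model and its analysis. Section V derives the lower bounds, and Section VI concludes. The longer proofs are in the appendices.

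*Notation:* Inequalities between vectors are componentwise, and $\mathbf 1$ is the all-ones vector. We write $\mathrm{Haar}(N)$ for the uniform law on $N\times N$ orthogonal matrices, and $\varphi_v$ for the density of $\mathcal N(\mathbf 0,v\mathbf I)$. The symbols $G,\mathbf g,\boldsymbol\xi$, with or without subscripts, denote independent standard Gaussian variables and vectors. Logarithms are natural.

## II. System Model and Problem Formulation

### A. Measurement and Query Model

The signal $\mathbf x\in\mathbb R^n$ is observed through conditionally independent outputs

$$y_i\sim \mathsf P\big(\cdot\mid(\mathbf{Ax})_i+\sigma\xi_i\big),\quad i=1,\dots,m,\qquad \mathbf A=\mathbf{UDV}^{\mathsf T}.\tag{1}$$

Here $\mathsf P$ is any Markov kernel into a standard Borel space, such as the identity, a quantizer, or the modulus.

**Definition 1 (Query algorithm).** The algorithm knows $\mathbf y$, $\mathbf D$, and the model distributions, and it may be randomized. In each query, it selects a vector and one of $\mathbf V^{\mathsf T},\mathbf V,\mathbf U,\mathbf U^{\mathsf T}$, and it receives their exact product. Its queries and its output $\hat{\mathbf x}$ are arbitrary measurable functions of what it has seen.

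A product with $\mathbf A$, $\mathbf A^{\mathsf T}$, or any function of $\mathbf A^{\mathsf T}\mathbf A$ costs two queries. We measure performance by

$$\mathrm{err}=\min_{a\in\mathbb R}\frac1n\|a\hat{\mathbf x}-\mathbf x\|^2,$$

which is at most the usual squared error and forgives an incorrect sign or scale.

### B. Assumptions

**Assumption 1.** The matrices $\mathbf U\sim\mathrm{Haar}(m)$ and $\mathbf V\sim\mathrm{Haar}(n)$ are independent, and $m/n\to\alpha\in(0,\infty)$. The rectangular diagonal matrix $\mathbf D$ is deterministic with $\|\mathbf D\|\le\kappa$. The empirical eigenvalue distribution of $\mathbf D^{\mathsf T}\mathbf D$ converges weakly to the law of a variable $\Lambda$ with $\mathbb E\Lambda>0$.

A random $\mathbf D$ that is independent of everything else and satisfies these conditions almost surely for large $n$ is handled by conditioning. This covers i.i.d. Gaussian matrices.

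**Assumption 2.** The entries of $\mathbf x$ are i.i.d. copies of a nonconstant variable $X$ with $\rho=\mathbb EX^2<\infty$. The quantities $\mathbf x,\boldsymbol\xi,\mathbf U,\mathbf V$ are independent, and $\sigma>0$.

The noise may be arbitrarily weak, but it cannot be dropped. If $\mathbf y=\mathbf{Ax}$ with Gaussian $\mathbf A$ and binary $\mathbf x$, the single equation $\langle\mathbf A^{\mathsf T}\mathbf y,\mathbf x\rangle=\|\mathbf y\|^2$ determines $\mathbf x$ almost surely.

Put $\rho_z=\rho\,\mathbb E\Lambda/\alpha$. We organize the model into four *ports*:

| Port $j$ | Hidden vector $\mathbf u_j^\star$ | Matrix $\mathbf O_j$ | Partner $j'$ | Dimension $n_j$ | Power $\rho_j$ |
|---|---|---|---|---|---|
| 1 | $\mathbf x$ | $\mathbf V^{\mathsf T}$ | 2 | $n$ | $\rho$ |
| 2 | $\mathbf V^{\mathsf T}\mathbf x$ | $\mathbf V$ | 1 | $n$ | $\rho$ |
| 3 | $\mathbf{DV}^{\mathsf T}\mathbf x$ | $\mathbf U$ | 4 | $m$ | $\rho_z$ |
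| 4 | $\mathbf{Ax}$ | $\mathbf U^{\mathsf T}$ | 3 | $m$ | $\rho_z$ |

A query at port $j$ is a product with $\mathbf O_j$, and its answer arrives at port $j'$. We have $\mathbf O_j\mathbf u_j^\star=\mathbf u_{j'}^\star$, and $\|\mathbf u_j^\star\|^2/n_j\to\rho_j$ in probability.

### C. Heuristic Analysis via State Evolution

State evolution treats the two sides of each Haar matrix as independent. Accordingly, define the *decoupled model* $\mathbb Q$ by

$$\mathbf u_1=\mathbf x,\quad \mathbf u_2\sim\mathcal N(\mathbf 0,\rho\mathbf I_n),\quad \mathbf u_3=\mathbf D\mathbf u_2,\quad \mathbf u_4\sim\mathcal N(\mathbf 0,\rho_z\mathbf I_m),$$

where $\mathbf u_1,\mathbf u_2,\mathbf u_4,\mathbf U,\mathbf V$ are independent, and $\mathbf y$ is generated as in (1) with $\mathbf u_4$ in place of $\mathbf{Ax}$.

Suppose we observe $\mathbf y$ and $\sqrt{\gamma_j}\mathbf u_j+\mathbf g_j$ for $j=1,\dots,4$. The limiting minimum mean square errors per coordinate are

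$$
\begin{aligned}
M_1(\boldsymbol\gamma)&=\mathrm{mmse}(X\mid\sqrt{\gamma_1}X+G),&
M_2(\boldsymbol\gamma)&=\mathbb E\frac{1}{\rho^{-1}+\gamma_2+\Lambda\gamma_3},\\
M_4(\boldsymbol\gamma)&=\mathrm{mmse}(Z\mid Y,\sqrt{\gamma_4}Z+G),&
M_3(\boldsymbol\gamma)&=\frac1\alpha\,\mathbb E\frac{\Lambda}{\rho^{-1}+\gamma_2+\Lambda\gamma_3},
\end{aligned}
$$

where $(Z,Y)$ is one coordinate of $(\mathbf u_4,\mathbf y)$. Heuristically, port $j$ sends to its partner the precision gained in excess of what it already had:

$$F_{j'}(\boldsymbol\gamma)=\frac1{M_j(\boldsymbol\gamma)}-\frac1{\rho_j}-\gamma_j.\tag{2}$$

The map $F:[0,\infty)^4\to\mathbb R^4$ is the state evolution of Bayes-optimal GVAMP [8], [9], [11]. Its standard properties are proved in Appendix A.

**Lemma 1.** Each $M_j$ is positive, continuous, and nonincreasing. Each $F_j$ is nonnegative, continuous, nondecreasing, and independent of $\gamma_j$. For every $\eta\ge0$, the iteration $\boldsymbol\gamma\leftarrow F(\boldsymbol\gamma)+\eta\mathbf 1$ started at $\mathbf 0$ increases to a finite fixed point $\boldsymbol\gamma(\eta)$, which is nondecreasing in $\eta$.

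We call

$$\boldsymbol\gamma^+=\lim_{\eta\downarrow0}\boldsymbol\gamma(\eta)$$

the *first stable fixed point*. The limit in $\eta$ allows the recursion to leave an unstable fixed point, as a spectral method would.

## III. Preliminaries

For $\mathbf p\ne\mathbf 0$, let $\mathbf H(\mathbf p)$ be the signed Householder reflection whose first column is $\mathbf p/\|\mathbf p\|$. HD rests on the following fact.

**Lemma 2 ([2, Lemma 1]; see also [1]).** If $\mathbf g\in\mathbb R^N$, $\mathbf Q\sim\mathrm{Haar}(N-1)$, and $\mathbf v\ne\mathbf 0$ are independent, then $\mathbf H(\mathbf g)\,\mathrm{diag}(1,\mathbf Q)\,\mathbf H(\mathbf v)^{\mathsf T}$ is $\mathrm{Haar}(N)$ and independent of $\mathbf v$.

Let $j_t$, $\mathbf v_t$, and $\mathbf w_t=\mathbf O_{j_t}\mathbf v_t$ be the port, the vector, and the answer of query $t$. Let $\mathcal E_j^t$ be the span of the first $t$ queries and answers that belong to port $j$, and let $\boldsymbol\Pi_j^t$ be the projector onto its orthogonal complement.

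The algorithm already knows $\mathbf O_j$ on $\mathcal E_j^{t-1}$. We may therefore assume that it is *normalized*, meaning that $\mathbf v_t$ is a unit vector orthogonal to $\mathcal E_{j_t}^{t-1}$. A redundant query is replaced by any such vector.

**Lemma 3.** Suppose the queries depend only on earlier answers and on data $\omega$ independent of $(\mathbf U,\mathbf V)$. Given $\omega,\mathbf w_1,\dots,\mathbf w_t$, the restrictions of $\mathbf V^{\mathsf T}$ to $(\mathcal E_1^t)^\perp$ and of $\mathbf U$ to $(\mathcal E_3^t)^\perp$ are independent uniform isometries onto $(\mathcal E_2^t)^\perp$ and $(\mathcal E_4^t)^\perp$. In particular, the next answer is uniform on the unit sphere of the unexplored space at its port.

*Proof.* Use induction on $t$. Given the past, the next query is fixed. Apply Lemma 2, in orthonormal bases, to the queried restriction or its transpose. The answer is $\mathbf g/\|\mathbf g\|$, and the new restriction is represented by $\mathbf Q$, which is independent of $\mathbf g$. The other matrix is unaffected. ∎

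## IV. Statistically Equivalent Model and Asymptotic Analysis

### A. Statistically Equivalent Model

Define the coefficient of query $t$ and the residual energy at port $j$ by

$$b_t=\frac{\langle\mathbf v_t,\mathbf u^\star_{j_t}\rangle}{\sqrt{n_{j_t}}}=\frac{\langle\mathbf w_t,\mathbf u^\star_{j_t'}\rangle}{\sqrt{n_{j_t}}},\qquad R_j^t=\frac{\|\boldsymbol\Pi_j^t\mathbf u_j^\star\|^2}{n_j}.$$

Then $R_j^t=R_{j'}^t$, and query $t$ lowers $R_{j_t}$ by $b_t^2$.

**Theorem 1 (Statistically Equivalent Model).** Let $j=j_t$ and $N=n_j$, and suppose $R_j^t>0$. Given the hidden vectors, $\mathbf y$, the algorithm's random seed, and the earlier answers,

$$\sqrt{N R_j^{t-1}/R_j^t}\;\mathbf w_t\overset{d}{=}\theta_t\,\boldsymbol\Pi_{j'}^{t-1}\mathbf u_{j'}^\star+\sqrt N\,\hat{\mathbf g}_t,\qquad \theta_t=\frac{b_t}{\sqrt{R_j^{t-1}R_j^t}},\tag{3}$$

where $\hat{\mathbf g}_t$ is uniform on the unit sphere orthogonal to $\mathcal E_{j'}^{t-1}$ and $\mathbf u_{j'}^\star$.

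*Proof.* See Appendix B. ∎

Thus query $t$ resembles a Gaussian observation of $\mathbf u^\star_{j'}$ with SNR $\theta_t^2=1/R_j^t-1/R_j^{t-1}$. We define the accumulated SNR vector $\mathbf S^t$ by

$$S_j^t=\sum_{s\le t:\ j_s'=j}\theta_s^2,$$

with $\theta_s^2=\infty$ if the corresponding residual vanishes. Telescoping gives

$$\frac1{R_j^t}=\frac1{R_j^0}+S_j^t+S_{j'}^t.\tag{4}$$

Theorem 1 alone gives no lower bound. The coefficients $\theta_t$ are real numbers that depend on the hidden vectors, and they could leak information that an ordinary Gaussian channel does not.

### B. Asymptotic Analysis

The next theorem shows that this leakage is negligible.

**Theorem 2 (State Evolution Inequality).** Under Assumptions 1 and 2, for all $K,\varepsilon>0$ there is $c>0$ with the following property. Consider a normalized algorithm with a deterministic port sequence $j_1,\dots,j_T$, where $T\le cn$. With probability tending to one, uniformly over such algorithms, every $t\le T$ with $\mathbf S^{t-1}\le K\mathbf 1$ satisfies

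$$R_{j_t}^t\ge M_{j_t}(\mathbf S^{t-1})-\varepsilon,\tag{5}$$

$$S_{j_t'}^t\le F_{j_t'}(\mathbf S^{t-1})+\varepsilon.\tag{6}$$

*Proof.* See Appendix C. ∎

**Remark 1 (No accumulation of errors).** Inequality (6) bounds the total SNR at a port, rather than its increment. The slack $\varepsilon$ therefore does not add up over the queries.

## V. Optimality of GVAMP

### A. Lower Bounds

A *schedule* is a fixed list of ports $p_1,\dots,p_k$. An algorithm follows it if its queries form $k$ consecutive phases, with all queries in phase $i$ made at port $p_i$. Set $\boldsymbol\gamma^{(0)}=\mathbf 0$, and obtain $\boldsymbol\gamma^{(i)}$ from $\boldsymbol\gamma^{(i-1)}$ by replacing coordinate $p_i'$ with $F_{p_i'}(\boldsymbol\gamma^{(i-1)})$.

**Theorem 3.** Let Assumptions 1 and 2 hold, and let $\varepsilon>0$.

(i) There is $c>0$ such that every algorithm making at most $cn$ queries satisfies
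$$\mathrm{err}\ge M_1(\boldsymbol\gamma^+)-\varepsilon$$
with probability tending to one.

(ii) For every schedule $p_1,\dots,p_k$, there is $c>0$ such that every algorithm following it with at most $cn$ queries satisfies $\mathrm{err}\ge M_1(\boldsymbol\gamma^{(k)})-\varepsilon$ with probability tending to one.

In both parts, the convergence is uniform over the algorithms.

*Proof.* (i) By inserting dummy queries, at most four times as many queries suffice to visit the ports in a fixed cyclic order. Append $\hat{\mathbf x}$ as a final query at port 1, and normalize. If $T$ is the resulting number of queries, then $\hat{\mathbf x}\in\mathcal E_1^T$, so $\mathrm{err}\ge R_1^T$.

Choose $0<\eta\le\varepsilon/2$ with $M_1(\boldsymbol\gamma(\eta))\ge M_1(\boldsymbol\gamma^+)-\varepsilon/2$. Apply Theorem 2 with tolerance $\eta$ and $K=\max_j\gamma_j(\eta)$. If $\mathbf S^{t-1}\le\boldsymbol\gamma(\eta)$, then (6) and monotonicity give

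$$S^t_{j_t'}\le F_{j_t'}(\boldsymbol\gamma(\eta))+\eta=\gamma_{j_t'}(\eta).$$

The other coordinates do not change, so $\mathbf S^t\le\boldsymbol\gamma(\eta)$ for all $t$ by induction. Now (5) gives $R_1^T\ge M_1(\boldsymbol\gamma(\eta))-\eta\ge M_1(\boldsymbol\gamma^+)-\varepsilon$.

(ii) Pad the phases to a common deterministic length and append $\hat{\mathbf x}$ as before. For $0<\eta\le1$, define $\boldsymbol\gamma^{(i),\eta}$ using $F+\eta\mathbf 1$ in place of $F$. These vectors are bounded by $\boldsymbol\gamma(1)$ and converge to $\boldsymbol\gamma^{(i)}$ as $\eta\downarrow0$.

Apply Theorem 2 with tolerance $\eta$ and $K=\max_j\gamma_j(1)$. During phase $i$, only coordinate $p_i'$ changes, and $F_{p_i'}$ does not depend on it. By (6) and induction, the SNR vector after phase $i$ is at most $\boldsymbol\gamma^{(i),\eta}$. Hence $\mathrm{err}\ge M_1(\boldsymbol\gamma^{(k),\eta})-\eta$ by (5), and a small $\eta$ gives the claim. ∎

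**Remark 2 (Tightness of the error).** The matching upper bound is known, and our proofs do not use it. Under the Lipschitz and moment conditions of [6], [9], GVAMP repeats the schedule $1,3,4,2$ with one query per phase, and its limiting error is the state evolution value. These values decrease to $M_1(\boldsymbol\gamma(0))$.

Moreover, $\boldsymbol\gamma^+=\boldsymbol\gamma(0)$ whenever $F$ has a Jacobian $\mathbf J$ at $\boldsymbol\gamma(0)$ with spectral radius below one. Indeed, $\mathbf J$ is nonnegative, so $\mathbf p=(\mathbf I-\mathbf J)^{-1}\mathbf 1\ge\mathbf 1$. For small $h>0$,

$$F(\boldsymbol\gamma(0)+h\mathbf p)+\tfrac h2\mathbf 1\le\boldsymbol\gamma(0)+h\mathbf p,$$

which gives $\boldsymbol\gamma(h/2)\le\boldsymbol\gamma(0)+h\mathbf p$. In this case, a constant number of queries comes within $\varepsilon$ of $M_1(\boldsymbol\gamma^+)$, while $cn$ queries cannot improve on it by $\varepsilon$. When $\boldsymbol\gamma^+\ne\boldsymbol\gamma(0)$, we claim only the lower bound.

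**Remark 3 (Tightness of the query count).** With $n$ products, an algorithm learns $\mathbf A$ and can attain the Bayes risk. Thus any target error strictly between the Bayes risk and $M_1(\boldsymbol\gamma^+)$ has query complexity $\Theta(n)$.

**Remark 4 (Weak recovery).** In sign-symmetric models such as phase retrieval with a centered prior, $F(\mathbf 0)=\mathbf 0$. If this fixed point is linearly stable, then $\boldsymbol\gamma^+=\mathbf 0$. No algorithm with $o(n)$ queries then achieves nonvanishing correlation with $\pm\mathbf x$. The stability threshold is the algorithmic weak-recovery threshold computed in [11].

### B. Example: The Linear Model

Write $\mathsf m(r)=\mathrm{mmse}(X\mid\sqrt rX+G)$.

**Corollary 1.** Let $\mathbf y=\mathbf{Ax}+\sigma\boldsymbol\xi$, where $\mathbf U$ is either Haar or a fixed orthogonal matrix. Suppose $r>0$ satisfies

$$\mathbb E\frac{1}{1/\mathsf m(r)-r+\Lambda/\sigma^2}>\mathsf m(r).\tag{7}$$

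Then for every $\varepsilon>0$ there is $c>0$ such that every algorithm with at most $cn$ queries has $\mathrm{err}\ge\mathsf m(r)-\varepsilon$ with probability tending to one. For i.i.d. $\mathcal N(0,1/n)$ entries, (7) is equivalent to

$$r>\frac{\alpha}{\sigma^2+\mathsf m(r)}.$$

*Proof.* Here $F_3\equiv\sigma^{-2}$. Set $\bar\gamma_1=r$ and $\bar\gamma_3=\sigma^{-2}+\eta$, and then successively $\bar\gamma_2=F_2(\bar{\boldsymbol\gamma})+\eta$ and $\bar\gamma_4=F_4(\bar{\boldsymbol\gamma})+\eta$. At $\eta=0$, condition (7) says that $F_1(\bar{\boldsymbol\gamma})<r$. Hence $F(\bar{\boldsymbol\gamma})+\eta\mathbf 1\le\bar{\boldsymbol\gamma}$ for small $\eta>0$. It follows that $\gamma_1^+\le r$, and Theorem 3 applies.

An instance with a fixed left factor $\mathbf U_0$ can be simulated from a Haar instance by computing $\mathbf U_0\mathbf U^{\mathsf T}\mathbf y$, which costs one query.

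For Gaussian matrices, the Marchenko–Pastur equation identifies the left side of (7) as the positive root $z$ of

$$\Big(\frac1{\mathsf m(r)}-r\Big)z+\frac{\alpha z}{\sigma^2+z}=1.$$

The left side of this equation increases in $z$. Evaluating it at $z=\mathsf m(r)$ gives the last claim. ∎

For example, take equiprobable $X=\pm1$ and a Gaussian matrix with $0<\alpha\le0.44$. Since $\mathsf m(1)=1-\mathbb E\tanh(1+G)\approx0.4496$, reaching an error below $0.44$ requires $\Omega(n)$ products at every $\sigma>0$.

In contrast, exhaustive least squares reaches any error $\varepsilon>0$ once $\sigma$ is small. Its output satisfies $\|\mathbf A(\hat{\mathbf x}-\mathbf x)\|\le3\sigma\sqrt m$ with high probability. A fixed candidate with error at least $\varepsilon$ satisfies this bound with probability at most $(9e\sigma^2/\varepsilon)^{m/2}$, and there are only $2^n$ candidates.

## VI. Conclusion

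We showed that the state evolution of GVAMP limits every algorithm that uses at most a small linear number of matrix-vector products. The hard phase of noisy generalized linear models is therefore an unconditional barrier in this access model. The proof combines HD with a likelihood comparison that needs no regularity of the algorithm. It remains to determine the exact error attainable with $\tau n$ products for a given $\tau>0$, and to treat structured matrices.

## Appendix A: Proof of Lemma 1

Monotonicity of $M_j$ is data processing. Continuity is clear for $M_2,M_3$. For $M_1,M_4$, it follows from the continuity of the scalar minimum mean square error in the SNR [23], applied conditionally on $Y$ for $M_4$.

Positivity is clear for $M_2,M_3$. It holds for $M_1$ because the posterior of $X$ is equivalent to its nondegenerate prior. Revealing the input of $\mathsf P$ gives $1/M_4\le\rho_z^{-1}+\gamma_4+\sigma^{-2}$.

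Suppose an estimate of $\mathbf u_j$ has error $M$ per coordinate. A linear correction using an independent observation of SNR $h$ reduces this error to $M/(1+hM)$. Hence $1/M_j-\gamma_j$ is nondecreasing in $\gamma_j$, so $F$ is nondecreasing. Starting from the zero estimate gives $F\ge\mathbf 0$. By inspection, $F_j$ does not depend on $\gamma_j$.

Finally, $F_3\le\sigma^{-2}$, and Jensen's inequality gives $F_1\le\gamma_3\mathbb E\Lambda$. Set $\bar\gamma_3=\sigma^{-2}+\eta$ and $\bar\gamma_1=\bar\gamma_3\mathbb E\Lambda+\eta$, and then successively $\bar\gamma_2=F_2(\bar{\boldsymbol\gamma})+\eta$ and $\bar\gamma_4=F_4(\bar{\boldsymbol\gamma})+\eta$. Then $F(\bar{\boldsymbol\gamma})+\eta\mathbf 1\le\bar{\boldsymbol\gamma}$. The iteration is therefore increasing and bounded, and its limit is a fixed point. Monotonicity in $\eta$ follows by induction. ∎

## Appendix B: Proof of Theorem 1

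Regard $\mathbf V^{\mathsf T}\mathbf u_1^\star$ and $\mathbf U\mathbf u_3^\star$ as two preliminary queries. The vector $\mathbf y$ is a function of their answers and of independent randomness. Lemma 3 therefore applies with $\mathbf u_j^\star$ added to each explored space.

The component of $\mathbf v_t$ along $\boldsymbol\Pi_j^{t-1}\mathbf u_j^\star$ is mapped to $b_t\boldsymbol\Pi_{j'}^{t-1}\mathbf u_{j'}^\star/(\sqrt N R_j^{t-1})$. The remaining component is unexplored and has squared norm $1-b_t^2/R_j^{t-1}=R_j^t/R_j^{t-1}$. By Lemma 3, its image has direction $\hat{\mathbf g}_t$. Adding the two images and rescaling gives (3). ∎

## Appendix C: Proof of Theorem 2

Section C-A proves a tail bound in the decoupled model. Sections C-B and C-C smooth the true model and freeze its coefficients. Section C-D compares likelihoods, and Section C-E completes the proof.

All bounds are uniform over the algorithm, so we fix its random seed. Constants $C$ depend only on $K$ and the model parameters, and $n$ is sufficiently large.

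### C-A. Auxiliary Lemma

**Lemma 4.** For all $K,\varepsilon>0$ there is $c_1>0$ such that the following holds for large $n$, every $j$, and every $\boldsymbol\gamma\in[0,K]^4$. If $\tilde{\mathbf u}$ is a function of $\mathbf y$, the observations $\sqrt{\gamma_l}\mathbf u_l+\mathbf g_l$, and independent randomness, then in the decoupled model

$$\mathbb Q\Big(\|\mathbf u_j-\tilde{\mathbf u}\|^2\le n_j\big(M_j(\boldsymbol\gamma)-\varepsilon\big)\Big)\le e^{-c_1n}.$$

*Proof.* Observations at a lower SNR can be simulated from those at a higher SNR. By uniform continuity of $M_j$, it suffices to treat a finite grid of vectors $\boldsymbol\gamma$, with $\varepsilon$ halved. Fix one such vector. Given the observations, the coordinates of $\mathbf u_j$ are independent. By Markov's inequality, it suffices to show that for every $\zeta>0$ there is $\lambda>0$ with

$$\mathbb E\,e^{-\lambda\|\mathbf u_j-\tilde{\mathbf u}\|^2}\le e^{-\lambda n_j(M_j-\zeta)}.\tag{8}$$

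For $j=2,3$, the posterior coordinates are Gaussian. Their variances $v_i$ are deterministic and bounded, with average tending to $M_j$. Each coordinate contributes at most $(1+2\lambda v_i)^{-1/2}\le e^{-\lambda v_i+\lambda^2v_i^2}$, which gives (8) for small $\lambda$.

For $j=1,4$, the coordinate posteriors are i.i.d. copies of a random law $\mu$. Define

$$\psi_\lambda(\mu)=\inf_{z\in\mathbb R}\int\frac{1-e^{-\lambda(u-z)^2}}{\lambda}\,\mu(du).$$

The left side of (8) is at most $(1-\lambda\mathbb E\psi_\lambda(\mu))^{n_j}$. As $\lambda\downarrow0$, the quantity $\psi_\lambda(\mu)$ increases and is bounded by $\mathrm{var}(\mu)$. Take near-minimizers converging along a subsequence in $[-\infty,\infty]$. Fatou's lemma shows that the limit is exactly $\mathrm{var}(\mu)$. Monotone convergence then gives $\mathbb E\psi_\lambda(\mu)\to M_j$, proving (8). ∎

### C-B. Smoothing

Let $\delta>0$ be small, to be chosen last, and take $c=\delta^2$. Define

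$$\mathcal T=\Big\{\big|\,\|\mathbf u_j^\star\|^2/n_j-\rho_j\big|\le\delta\ \text{ for all }j\Big\}.$$

Its probability under the true law $\mathbb P$ tends to one.

Define a law $\mathbb P_\delta$ by keeping $(\mathbf x,\mathbf U,\mathbf V)$ unchanged and setting

$$\mathbf u_1=\mathbf x,\quad \mathbf u_2=\mathbf V^{\mathsf T}\mathbf u_1+\delta\boldsymbol\xi_1,\quad \mathbf u_3=\mathbf D\mathbf u_2,\quad \mathbf u_4=\mathbf U\mathbf u_3+\delta\boldsymbol\xi_2.$$

Generate $\mathbf y$ from $\mathbf u_4+\sigma\boldsymbol\xi$. The starred vectors, coefficients, and residuals remain the same functions of $(\mathbf x,\mathbf U,\mathbf V,\mathbf y)$ as before.

Given $(\mathbf x,\mathbf U,\mathbf V)$, the input of $\mathsf P$ is $\mathcal N(\mathbf{Ax},\sigma^2\mathbf I)$ under $\mathbb P$. Under $\mathbb P_\delta$, it is $\mathcal N(\mathbf{Ax},\boldsymbol\Sigma)$, where $\sigma^2\mathbf I\preceq\boldsymbol\Sigma\preceq(\sigma^2+C\delta^2)\mathbf I$. The ratio of the first density to the second is at most $\det(\boldsymbol\Sigma/\sigma^2)^{1/2}$. Therefore

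$$\mathbb P(B)\le e^{C\delta^2n}\,\mathbb P_\delta(B)\tag{9}$$

for every event $B$ determined by $(\mathbf x,\mathbf U,\mathbf V,\mathbf y)$.

Let $\mathcal W=\{\|\boldsymbol\xi_1\|^2\le4n,\ \|\boldsymbol\xi_2\|^2\le4m\}$. Its complement has probability at most $2e^{-\min(m,n)/2}$. On $\mathcal W$,

$$\|\mathbf u_j-\mathbf u_j^\star\|\le C\delta\sqrt n\quad\text{for all }j.\tag{10}$$

### C-C. Freezing the Coefficients

Fix $t\le T$ and write $j=j_t$. Let $B_t$ be the event that $\mathcal T$ holds, $\mathbf S^{t-1}\le K\mathbf 1$, and (5) fails at time $t$. By (4), on $B_t$ every residual up to time $t-1$ is at least

$$R_*=\big(2K+2/\min(\rho,\rho_z)\big)^{-1}.$$

Also, $\mathbf b=(b_1,\dots,b_t)$ has norm at most $C$.

Choose a $\delta$-net of this ball with at most $(C/\delta)^t$ points. Keep only those points $\mathbf a$ that lie within $\delta$ of $\mathbf b$ for some outcome in $B_t$. For each such point and each $s<t$, define

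$$\hat R_l^s=\rho_l-\!\!\sum_{r\le s:\ j_r\in\{l,l'\}}\!\!a_r^2,\qquad \hat\theta_s=\frac{a_s}{\sqrt{\hat R_{j_s}^{s-1}\hat R_{j_s}^s}},\qquad \hat S_l=\sum_{s<t:\ j_s'=l}\hat\theta_s^2.$$

On $B_t\cap\{\|\mathbf b-\mathbf a\|\le\delta\}$, Cauchy–Schwarz gives $\sum_s|a_s^2-b_s^2|\le C\delta$. Since the residuals are bounded below,

$$|\hat R_l^s-R_l^s|\le C\delta,\qquad |\hat S_l-S_l^{t-1}|\le C\delta.\tag{11}$$

In particular, for small $\delta$, every retained point satisfies $\hat R_l^s\ge R_*/2$ and $\hat{\mathbf S}\le(K+1)\mathbf 1$.

Define the estimator

$$\tilde{\mathbf u}=\sqrt{n_j}\Big(\sum_{s\le t:\ j_s=j}a_s\mathbf v_s+\sum_{s<t:\ j_s=j'}a_s\mathbf w_s\Big).$$

It depends only on $\mathbf y$ and the first $t-1$ answers. Put $\beta_s=\langle\mathbf w_s,\mathbf u_{j_s'}\rangle/\sqrt{n_{j_s}}$. For a sufficiently large $C$, let $\mathcal G_{\mathbf a}$ be the event that

$$\Big|\frac{\|\boldsymbol\Pi_l^s\mathbf u_l\|^2}{n_l}-\hat R_l^s\Big|\le C\delta\quad\text{for all }l\text{ and }0\le s<t,\tag{12}$$

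$$\sum_{s<t}(\beta_s-a_s)^2\le C\delta^2,\tag{13}$$

$$\frac{\|\mathbf u_j-\tilde{\mathbf u}\|^2}{n_j}\le M_j(\hat{\mathbf S})-\frac\varepsilon2.\tag{14}$$

This event belongs to $\mathcal F=\sigma(\mathbf u_1,\dots,\mathbf u_4,\mathbf y,\mathbf w_1,\dots,\mathbf w_{t-1})$. For small $\delta$,

$$B_t\cap\mathcal W\cap\{\|\mathbf b-\mathbf a\|\le\delta\}\subseteq\mathcal G_{\mathbf a}.\tag{15}$$

Indeed, (12) follows from (10) and (11). Inequality (13) follows from (10) and Bessel's inequality, because the answers at each port are orthonormal. Finally, $\tilde{\mathbf u}$ is within $\delta\sqrt{n_j}$ of the projection of $\mathbf u_j^\star$ onto $\mathcal E_j^t$. The left side of (14) is thus at most $R_j^t+C\delta$. The failure of (5), together with (11) and uniform continuity of $M_j$, gives (14).

### C-D. Comparison of Likelihoods

Define $\mathbb Q_{\mathbf a}$ on $\mathcal F$ as follows. Draw $(\mathbf u_1,\dots,\mathbf u_4,\mathbf y)$ from $\mathbb Q$, and run the algorithm with the artificial answers

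$$\mathbf w_s=\frac{\boldsymbol\Pi_{j_s'}^{s-1}(\hat\theta_s\mathbf u_{j_s'}+\mathbf g_s)}{\|\boldsymbol\Pi_{j_s'}^{s-1}(\hat\theta_s\mathbf u_{j_s'}+\mathbf g_s)\|},\qquad s<t.\tag{16}$$

This is the model (3) with deterministic coefficients and Gaussian noise.

**Lemma 5.** Put $L=(\rho/\hat R_1^{t-1})^{n/2}(\rho_z/\hat R_3^{t-1})^{m/2}$. On $\mathcal G_{\mathbf a}$, the densities of the laws restricted to $\mathcal F$ satisfy

$$\frac{d\mathbb P_\delta}{d\mathbb Q}\le e^{C\delta n}L,\qquad \frac{d\mathbb Q_{\mathbf a}}{d\mathbb Q}\ge e^{-C\delta n}L.$$

*Proof of the upper bound.* Before restriction to $\mathcal F$, the density is

$$\frac{\varphi_{\delta^2}(\mathbf u_2-\mathbf V^{\mathsf T}\mathbf u_1)}{\varphi_\rho(\mathbf u_2)}\cdot\frac{\varphi_{\delta^2}(\mathbf u_4-\mathbf U\mathbf u_3)}{\varphi_{\rho_z}(\mathbf u_4)}.$$

We take its conditional expectation given $\mathcal F$ under $\mathbb Q$. By Lemma 3, the two factors are conditionally independent.

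Consider the first factor. Let $k=\dim\mathcal E_2^{t-1}$ and $d=n-k$. The vector $\mathbf V^{\mathsf T}\mathbf u_1$ is the sum of a known vector in $\mathcal E_2^{t-1}$ and a vector $\mathbf s$ uniform on a centered sphere in the orthogonal complement. Hence the numerator has conditional expectation at most

$$(2\pi\delta^2)^{-k/2}\,p(\boldsymbol\Pi_2^{t-1}\mathbf u_2),$$

where $p$ is the density of $\mathbf s+\delta\mathbf g$ in dimension $d$.

By rotational invariance, $\|\mathbf s+\delta\mathbf g\|^2$ has the law of $\delta^2(g_1^2+g_2^2)$ plus an independent variable. Its density is therefore at most $1/(2\delta^2)$. Since $p$ is radial, Stirling's formula gives, for $\|\mathbf z\|^2=nR$ with $R\le C$,

$$p(\mathbf z)\le\frac{\Gamma(d/2)}{2\delta^2\pi^{d/2}\|\mathbf z\|^{d-2}}\le\frac{Cn}{\delta^2}(2\pi eR)^{-d/2}.$$

By (12), the relevant $R$ is within $C\delta$ of $\hat R_1^{t-1}\ge R_*/2$. The case $s=0$ of (12) gives $\varphi_\rho(\mathbf u_2)\ge(2\pi e\rho)^{-n/2}e^{-C\delta n}$. The first factor thus has conditional expectation at most

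$$\frac{Cn}{\delta^2}\Big(\frac C\delta\Big)^te^{C\delta n}\Big(\frac{\rho}{\hat R_1^{t-1}}\Big)^{n/2}.$$

Since $t\le\delta^2n$, the first two terms can be absorbed into $e^{C\delta n}$. The same calculation applies to the second factor.

*Proof of the lower bound.* Under $\mathbb Q$, Lemma 3 makes each answer uniform on the unit sphere of its unexplored space. Hence $d\mathbb Q_{\mathbf a}/d\mathbb Q=\prod_{s<t}\ell_s$, where $\ell_s$ is the conditional density of (16) relative to that uniform law.

Fix $s$. Write $N=n_{j_s}$ and $\hat R^s=\hat R^s_{j_s}$, and let $d$ be the dimension of the unexplored space. Put $\tilde R=\|\boldsymbol\Pi_{j_s'}^{s-1}\mathbf u_{j_s'}\|^2/N$. Integrating the Gaussian likelihood ratio over the radius gives

$$\ell_s=\mathbb E_{\varrho\sim\chi_d}\exp\Big(\sqrt N\,\hat\theta_s\beta_s\varrho-\frac N2\hat\theta_s^2\tilde R\Big).$$

Change the law of the radius to that of $\lambda\varrho$, where $\lambda^2=\hat R^{s-1}/\hat R^s$. The relative entropy of this change is $\frac d2(\lambda^2-1-\log\lambda^2)$. We have $d\le N$, $\hat\theta_s\lambda=a_s/\hat R^s$, and $\lambda^2-1=a_s^2/\hat R^s$. Jensen's inequality therefore gives

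$$\frac{\log\ell_s}{N}\ge\frac{a_s\beta_s}{\hat R^s}\frac{\mathbb E\varrho}{\sqrt N}-\frac{a_s^2\tilde R}{2\hat R^{s-1}\hat R^s}-\frac{a_s^2}{2\hat R^s}+\frac12\log\frac{\hat R^{s-1}}{\hat R^s}.$$

Because $\sqrt{d-1}\le\mathbb E\varrho\le\sqrt d$ and $d\ge N-T$, we have $|\mathbb E\varrho/\sqrt N-1|\le C\delta$. Also, $|\tilde R-\hat R^{s-1}|\le C\delta$ by (12). The first three terms cancel up to these errors and the difference $\beta_s-a_s$, so

$$\frac{\log\ell_s}{N}\ge\frac12\log\frac{\hat R^{s-1}}{\hat R^s}-C\big(|a_s||\beta_s-a_s|+\delta|a_s\beta_s|+\delta a_s^2\big).$$

By (13), $\|\mathbf a\|\le C$, and Cauchy–Schwarz, the error terms sum to at most $C\delta$. After multiplying by the respective dimensions, the logarithms telescope to $\log L$. ∎

### C-E. Main Proof of Theorem 2

Under $\mathbb Q_{\mathbf a}$, the estimator $\tilde{\mathbf u}$ is a function of $\mathbf y$ and the vectors $\hat\theta_s\mathbf u_{j_s'}+\mathbf g_s$. The coefficients are deterministic. An orthogonal transformation across the index $s$ therefore converts the observations at port $l$ into one observation of SNR $\hat S_l$ and independent noise.

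Apply Lemma 4 with $K+1$ and $\varepsilon/2$. By (14),

$$\mathbb Q_{\mathbf a}(\mathcal G_{\mathbf a})\le e^{-c_1n},$$

where $c_1$ does not depend on $\delta$. Lemma 5 then gives $\mathbb P_\delta(\mathcal G_{\mathbf a})\le e^{C\delta n-c_1n}$. Combining (9) and (15), and summing over $t$ and the net,

$$\mathbb P\Big(\bigcup_{t\le T}B_t\Big)\le e^{C\delta^2n}\Big[2e^{-\min(m,n)/2}+T\,(C/\delta)^T e^{C\delta n-c_1n}\Big].$$

Since $T\le\delta^2n$, the right side tends to zero when $\delta$ is small enough. Together with $\mathbb P(\mathcal T)\to1$, this proves (5).

To obtain (6), apply (5) with a smaller tolerance $\varepsilon_1$. A query at $j=j_t$ leaves $S_j$ unchanged, so (4) gives

$$S_{j'}^t=\frac1{R_j^t}-\frac1{R_j^0}-S_j^{t-1}\le\frac1{M_j(\mathbf S^{t-1})-\varepsilon_1}-\frac1{R_j^0}-S_j^{t-1}.$$

The function $M_j$ is bounded away from zero on $[0,K]^4$, and $R_j^0\to\rho_j$ in probability. For small $\varepsilon_1$, the right side is therefore at most $F_{j'}(\mathbf S^{t-1})+\varepsilon$, simultaneously for all relevant $t$, with probability tending to one. ∎
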